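\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{definition}[lem]{Definition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{theorem}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{conj}[lem]{Conjecture}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
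\newcommand{\cN}{\mathcal N}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{The rank of modular Jacobians of large prime power level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a fixed prime $p$ and tame level $N$, we prove that all but $O(p^{n/2})$ of the weight two newforms of level $Np^n$ have analytic rank at most one. Consequently the Mordell--Weil rank of $J_0(Np^n)$ is half its dimension up to an error $O(p^{n/2})$, which proves the conjecture of Brumer and Murty along these levels.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $J_0(R)$ be the Jacobian of the modular curve $X_0(R)$. Its $L$-function is a product of $L$-functions of weight two newforms. About half of the factors vanish at $s=1$ because of the sign of their functional equation, and any further vanishing is expected to be rare. This expectation goes back to Brumer \cite{Bru95} and Murty \cite{Mur95}, and is most often stated for prime $R$.

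\begin{conj}\label{conj}
As $R\to\infty$, the proportion of weight two newforms of level $R$ whose $L$-function has a multiple zero at $s=1$ tends to zero, and
\[ \rank J_0(R)(\QQ)\sim\tfrac12\dim J_0(R). \]
\end{conj}

Analytic methods give positive proportions. For prime $R$, Iwaniec--Sarnak \cite{IS00} prove that at least half of the even forms have a nonzero central value, and Kowalski--Michel--VanderKam \cite{KMV00} prove that at least $7/8$ of the odd forms have a simple zero. Under the generalized Riemann hypothesis, \cite{ILS00} raises these proportions to $9/16$ and $15/16$. For $R=p^n$, Balkanova--Frolenkov \cite{BF18} improve on work of Rouymi and obtain a nonzero central value for a quarter of all forms, counted with harmonic weights. Density one is known in thinner families, such as the twists of a single form \cite{Roh84}. To our knowledge, Conjecture \ref{conj} was not known along any sequence of levels.

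We prove it, with a square root saving, when the level grows through the powers of one prime. All newforms in this paper have trivial character.

\begin{theorem}\label{main}
Let $p$ be any prime and let $N\geq1$ be prime to $p$.
\begin{enumerate}
\item The number of newforms $f$ of weight two and level $Np^n$ with $\ord_{s=1}L(f,s)\geq2$ is $O(p^{n/2})$.
\item The number of newforms $f$ of even weight $k$, level $Np^n$ and root number $+1$ with $L(f,k/2)=0$ is $O(kp^{n/2})$.
\end{enumerate}
The implied constants depend only on $N$ and $p$.
\end{theorem}

For large $n$, the total number of newforms of weight $k$ and level $Np^n$ has order of magnitude $kp^n$.

\begin{cor}\label{rank}
As $n\to\infty$,
\begin{align*}
\rank J_0(Np^n)(\QQ)&=\tfrac12\dim J_0(Np^n)+O(p^{n/2}),\\
\ord_{s=1}L(J_0(Np^n),s)&=\tfrac12\dim J_0(Np^n)+O(np^{n/2}).
\end{align*}
Moreover $J_0(Np^n)$ has a quotient of dimension $\dim J_0(Np^n)-O(p^{n/2})$ whose Tate--Shafarevich group is finite and whose rank equals its analytic rank.
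\end{cor}

The method needs a high power of one prime in the level, and it gives no explicit constants. It says nothing about Conjecture \ref{conj} for prime $R$.

Our method has two points of contact with Fu's construction of large simple Iwasawa modules \cite{Fu25}. He induces a character from a torus and then passes to the locally analytic vectors with one fixed infinitesimal character. These vectors are already dense, because they can be cut off by characteristic functions of small cosets. A torus also appears in our argument, for the group $\PGL_2(\QQ_p)$: coinvariants under it interpolate the central values of forms of all weights and all levels $Np^n$. Density at one infinitesimal character, which we adapt in Lemma \ref{dense}, shows that a torsion Iwasawa module accounts for only boundedly many forms in each weight.

The proof has four steps. Completed modular symbols of tame level $N$ form an Iwasawa module $M$ with an action of a noetherian Hecke algebra $A$. In \S\ref{sec:hecke} we single out finitely many \emph{large} primes of $A$, and show that a constructible subset of $\Spec A$ which misses them contains only $O(p^{n/2})$ newforms of weight two and level $Np^n$. So it is enough to work generically on each large component.

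Next, the path from $0$ to $\infty$ gives a section of a coherent sheaf on $\Spec A$. By the $p$-adic Langlands correspondence this sheaf has generic rank two on each large component, and an involution splits it into two lines. It follows that, on a dense open subset of the component, either every even newform has a nonzero central value or none does.

To exclude the second case we change the prime. Each large component contains many forms of high weight and level prime to $p$, and these can be studied in the $\ell$-adic family for a prime $\ell\mid N$. This removes the primes of the level one at a time. We end at tame level $1$ and $p=2$, where there is only one large component.

Finally, $p$-adic logarithms of Heegner points are the values of a single element of $A$. One even form of weight two with nonzero central value makes this element nonzero on its component. The Gross--Zagier formula then treats both root numbers at once.

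Several ingredients have earlier sources. The splitting into two lines is an automorphic counterpart of the local sign decomposition of Burungale--Kobayashi--Nakamura--Ota \cite{BKNO25}. The class of $\{0,\infty\}$ in completed homology is closely related to Kato's class over a deformation space \cite{CW21,Nak23}. The counting bounds in \S\ref{sec:analytic} are due to Fu \cite{Fu24}, building on Ardakov--Wadsley \cite{AW14}, and to Harris \cite{Har79}; Calegari--Emerton \cite{CE09} used the latter to count automorphic forms. The induction on the level resembles the killing of ramification in the work of Khare--Wintenberger. The formula for logarithms of Heegner points comes from \cite{BDP13,LZZ18,KrL19}, and Loeffler \cite{Loe20} studies $p$-adic $L$-functions on deformation spaces.

\section{Notation}

Fix a prime $p$ and an isomorphism $\Qb\simeq\mathbb C$. Let $L$ be a finite extension of $\QQ_p$ with integers $\cO$, uniformizer $\varpi$ and residue field $\FF$. We extend scalars when convenient.

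Put $G=\PGL_2(\QQ_p)$ and $G_0=\PGL_2(\ZZ_p)$. For $m\geq1$ let $G_m$ be the image of $1+p^mM_2(\ZZ_p)$. Let $I_n\subset G_0$ consist of the matrices which are upper triangular modulo $p^n$. The image $G'$ of $\SL_2(\QQ_p)$ is open of finite index in $G$. Let $T$ be the diagonal torus and $T_0=T\cap G_0\simeq\ZZ_p^\times$. Write
\[ t_p=\mat p001,\qquad u(x)=\mat1x01,\qquad \bar u(y)=\mat10y1 . \]

The group $G_2$ is uniform of dimension three, and $G_2^{p^j}=G_{2+j}$ \cite{DDSMS99}. The ring $\Lambda=\cO[[G_2]]$ is a noetherian domain; let $Q$ be its skew field of fractions. An \emph{Iwasawa module} is a finitely generated $\cO[[G_0]]$-module $M$. It is \emph{torsion} if $Q\otimes_\Lambda M=0$. For a compact $p$-adic analytic group $H$, the ring $\FF[[H]]$, and hence $\cO[[H]]$, is prime if $H$ has no nontrivial finite normal subgroup, and is a domain if $H$ is torsion free \cite{AB07}.

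For $g=\mat abcd$ put $z\cdot g=(az+c)/(bz+d)$ and $j(g,z)=(bz+d)^2/\det g$. For even $k\geq2$, let $V_k$ be the space of polynomials of degree at most $k-2$, with
\begin{equation}\label{action}
(g\phi)(z)=j(g,z)^{\kappa}\phi(z\cdot g),\qquad \kappa=k/2-1 .
\end{equation}
This is a self-dual representation of $G$. Its $T$-invariant line is spanned by $\xi=z^\kappa$. Antidiagonal matrices act on $\xi$ by $(-1)^\kappa$.

For a newform $f$, let $\epsilon(f)$ be its root number, and call $f$ \emph{even} if $\epsilon(f)=1$. Let $\pi_f$ be its local component at $p$, an irreducible smooth representation of $G$ of infinite dimension. If $p^n$ exactly divides the level, then $\pi_f^{I_n}$ is a line, spanned by a newvector $x_f$ \cite{Cas73a}. We use three standard properties of $x_f$. It is not fixed by $u(1/p)$. The matrix $\mat0{-1}{p^n}0$ acts on it by the local root number $\epsilon_p(f)$. The normalized zeta integral at the centre is a $T$-invariant functional on $\pi_f$ which is nonzero on $x_f$, so
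\begin{equation}\label{newvector}
x_f\notin(t_p-1)\pi_f .
\end{equation}

\section{Analytic vectors and torsion Iwasawa modules}\label{sec:analytic}

Let $m\geq2$. For $g\in G_m$, both $j(g,z)-1$ and $z\cdot g-z$ lie in $p^2\ZZ_p\langle z\rangle$. So \eqref{action} defines an action of $G_m$ on $L\langle z\rangle$ for every $\kappa\in\ZZ_p$. This representation has an infinitesimal character. The next lemma is our form of the density statement of \cite{Fu25}: we evaluate at a point whose stabilizer is trivial instead of a torus.

\begin{lem}\label{dense}
Let $x\in\Qb$ be integral and of degree at least $3$ over $\QQ_p$. Put $E=L(x)$ and let $\kappa\in\ZZ_p$. The functions $g\mapsto j(g,x)^\kappa\phi(x\cdot g)$, with $\phi\in E[z]$, are dense in $C(G_m,E)$.
\end{lem}
\begin{proof}
No nontrivial element of $G$ fixes $x$. Hence $g\mapsto x\cdot g$ identifies $G_m$ with a compact subset of $E$. On such a set, the characteristic function of every open and closed subset is a uniform limit of polynomials \cite{Kap50}. Finally, $j(g,x)^\kappa$ is an invertible continuous function of $g$.
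\end{proof}

\begin{theorem}\label{torsion}
Let $M$ be a torsion Iwasawa module.
\begin{enumerate}
\item For each fixed $m$, the dimension of $\Hom_{G_m}(M,V_k)$ is bounded independently of $k$.
\item We have $\dim\Hom_{G_m}(M,V_k)\ll kp^{2m}$, uniformly in $k$ and $m$.
\end{enumerate}
\end{theorem}

These are the bounds of \cite{Fu24} and \cite{Har79}. We give proofs which are valid for every $p$. We may assume $m\geq2$.

\begin{proof}
(1) Over $\cO[[G_m]]$, the module $M$ is a quotient of a finite sum of modules $\cO[[G_m]]/\cO[[G_m]]\mu$ with $\mu\neq0$. So it suffices to bound the kernel of one such $\mu$ on $V_k$. By Taylor's formula, $\mu$ acts on polynomials by
\[ P_\kappa=\sum_{i\geq0}a_i\partial^i,\qquad a_i=\int j(g,z)^\kappa\,\frac{(z\cdot g-z)^i}{i!}\,d\mu(g)\in L\langle z\rangle , \]
where $\partial=d/dz$. For the Gauss norm we have $|a_i|\leq p^{-i}$, and each $a_i$ is continuous in $\kappa\in\ZZ_p$. If all $a_i$ vanished for some $\kappa$, then $\mu$ would kill the functions of Lemma \ref{dense}, and so would be zero. We may therefore let $d$ be the largest index for which $|a_d|$ is maximal. It is a locally constant function of $\kappa$, hence bounded. We show that $\ker P_\kappa$ has dimension at most $d$.

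Let $\mathcal K$ be the completion of $L(z)$ for the Gauss norm. The operator $\partial$ does not increase norms on $\mathcal K$. After dividing by $a_d$, we have $a_d=1$, $|a_i|\leq1$ for all $i$, and $|a_i|\leq\rho<1$ for $i>d$. Suppose that $\phi_0,\dots,\phi_d$ are independent polynomial solutions, and put $v_i=\partial^i(\phi_0,\dots,\phi_d)\in\mathcal K^{d+1}$. Let $\|\cdot\|$ be the quotient seminorm modulo the span of $v_0,\dots,v_{d-1}$, and put $\delta=\max_i\|v_i\|$. Applying $\partial^j$ to $\sum a_iv_i=0$ gives
\[ \|v_{d+j}\|\leq\max\Bigl(\rho\delta,\ \max_{i<d+j}\|v_i\|\Bigr). \]
By induction $\|v_i\|\leq\rho\delta$ for all $i$, so $\delta=0$. Thus $v_0,\dots,v_d$ are dependent over $\mathcal K$. This is impossible, since the Wronskian of the $\phi_i$ is nonzero.

(2) We may take $M=\Lambda/\Lambda\mu$ with $\mu\notin\varpi\Lambda$. The group $G_2$ acts trivially on the reduction of the lattice of integral polynomials in $V_k$. So the dimension in question is at most $(k-1)\dim_\FF(M/\varpi M)_{G_m}$. The graded ring of $\FF[[G_2]]$ is $\FF[X_1,X_2,X_3]$. The graded module of $(M/\varpi M)_{G_m}$ is cyclic, and is killed by the $X_i^{p^{m-2}}$ and by the leading form of $\mu$. If this form has degree $\delta$, counting monomials not divisible by its leading monomial gives the bound $\delta p^{2(m-2)}$.
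\end{proof}

\begin{lem}\label{lower}
Let $M$ be an Iwasawa module which is not torsion. There are $r\geq1$ and a torsion Iwasawa module $M'$ such that
\[ r\dim\Hom_{G_0}(M,W)\geq\dim W-\dim\Hom_{G_0}(M',W) \]
for all finite dimensional continuous representations $W$ of $G_0$.
\end{lem}
\begin{proof}
The group $G_0$ has no nontrivial finite normal subgroup, so the quotient ring $Q\otimes_\Lambda\cO[[G_0]]$ is simple artinian. It is therefore a quotient of $(Q\otimes_\Lambda M)^r$ for some $r$. Clearing denominators on the right gives a map $M^r\to\cO[[G_0]]$ with torsion cokernel $M'$. Now apply $\Hom_{G_0}(-,W)$.
\end{proof}

\section{Completed modular symbols and their Hecke algebra}\label{sec:hecke}

Fix $N$ prime to $p$. Let $\Gamma_N\subset\PGL_2(\QQ)$ be the image of the matrices in $\GL_2(\ZZ[1/p])$ which are upper triangular modulo $N$. Let $\Delta_0$ be the group of divisors of degree zero on $\mathbb P^1(\QQ)$, and write $\{r,s\}=[s]-[r]$. Let $\cS_N$ be the space of functions $\Phi:\Delta_0\times G\to L$ which are additive in the first variable, continuous in the second, and satisfy
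\[ \Phi(\gamma D,\gamma g)=\Phi(D,g)\qquad(\gamma\in\Gamma_N). \]
The group $G$ acts by right translation. We have $G=\Gamma_NG_0$, and $\Delta_0$ is finitely generated over $\Gamma_N\cap G_0$. Hence $\cS_N$, with the supremum norm, is an admissible unitary Banach representation.

Rational matrices act simultaneously on $D$ and $g$. This defines Hecke operators $T_\ell$ for $\ell\nmid Np$, Atkin--Lehner involutions $W_q$ for the exact divisors $q$ of $N$, and trace maps $\cS_N\to\cS_{N'}$ for $N'\mid N$. They are integral and commute with $G$. Let $\cS\subset\cS_N$ be the $N$-new subspace, consisting of the $\Phi$ such that every $W_q\Phi$ has trace zero to every proper divisor of $N$. Let $M$ be the $\cO$-dual of its unit ball. This is an Iwasawa module with an action of $G$, and $\cS$ is the space of continuous linear forms $M\to L$ \cite{ST02}.

For even $k$ put $\cH_k=\varinjlim_m\Hom_{G_m}(V_k,\cS)\otimes\Qb$. This is a smooth representation of $G$, and $\cH_k\otimes V_k$ embeds in $\cS\otimes\Qb$. Its elements are classical modular symbols of weight $k$, with a fixed sign at infinity. The Eichler--Shimura isomorphism \cite[\S4]{AS86} and multiplicity one give
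\begin{equation}\label{ES}
\cH_k=\cE_k\oplus\bigoplus_f\pi_f ,
\end{equation}
where $f$ runs over the newforms of weight $k$ and level $Np^n$ for some $n\geq0$. From now on, a newform means one of these. The $T_\ell$ act on $\pi_f$ by $\ell^{1-k/2}a_\ell(f)$, and they separate the summands. The space $\cE_k$ consists of boundary symbols. Counting cusps gives
\begin{equation}\label{cusps}
\dim\cE_k^{G_m}\ll p^{2m},\qquad\text{uniformly in }k .
\end{equation}
For a finite dimensional smooth representation $\tau$ of an open subgroup $U\subset G_0$, duality gives, over $\Qb$,
\begin{equation}\label{dual}
\Hom_U(M,\tau^*\otimes V_k)=\Hom_U(\tau,\cH_k).
\end{equation}

An irreducible Banach representation is called \emph{ordinary} if it is a subquotient of a continuous principal series induced from a unitary character. Such a principal series is irreducible, or has length two with a character as subrepresentation. We need the following consequence of the work of Pa\v{s}k\={u}nas--Tung, which holds for all $p$.

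\begin{theorem}\label{PT}
There is a finite product $Z$ of complete noetherian local $\cO$-algebras with finite residue fields, which acts functorially on the closed $G$-stable subquotients of powers of $M$, and an ideal $\fa\subset Z$, with the following properties.
\begin{enumerate}
\item The ring $\End_G(M)$ is finite over $Z$. If $\fm$ is the Jacobson radical of $Z$, then $M/\fm M$ has finite length over $G$.
\item Let $\Pi$ be the Banach dual of such a subquotient, and suppose that $Z$ acts on $\Pi$ through a character $y$. Then $\Pi$ has finite length. If $y(\fa)=0$, all its constituents are ordinary. If $y(\fa)\neq0$, it is a direct sum of copies of one absolutely irreducible representation, which is not ordinary.
\end{enumerate}
In (2) a finite extension of scalars is allowed.
\end{theorem}
\begin{proof}
The Pontryagin dual of $M$ is admissible, hence locally of finite length \cite[Thm 2.3.8]{Eme10}, and its socle has finite length. So it lies in finitely many blocks. After enlarging $L$, these are blocks as in \cite{PT21}; let $Z$ be the product of their centres. By \cite[Thm 1.1, Cor 1.5]{PT21}, each block is described by modules over an algebra which is finite over its centre, and this centre is complete, noetherian and local. The module corresponding to $M$ is finitely generated. This gives (1) and the finite length in (2).

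By \cite[Thms 1.2, 1.4]{PT21}, $Z[1/p]$ parametrizes two dimensional pseudorepresentations of $\mathrm{Gal}(\Qb/\QQ_p)$, compatibly with Colmez's functor. Let $\fa$ define the reducible locus. Colmez's functor is a bijection from absolutely irreducible non-ordinary representations to absolutely irreducible two dimensional Galois representations \cite{CDP14}, while $Z$ acts on ordinary representations through reducible points. This identifies the constituents of $\Pi$. If $y$ is irreducible, the Galois module attached to $\Pi$ satisfies the Cayley--Hamilton identity of $y$, so it is semisimple. Colmez's functor is fully faithful on the finite length representations with this single constituent \cite[\S1, \S6]{PT21}. Hence $\Pi$ is semisimple.
\end{proof}

Let $A\subset\End_G(M)$ be generated by $Z$, the $T_\ell$ and the $W_q$. It is commutative and finite over $Z$, so it is noetherian, semilocal and compact. It preserves \eqref{ES}, and acts on $\pi_f$ by a continuous character $\lambda_f:A\to\Qb$. We have
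\begin{equation}\label{sign}
\epsilon(f)=(-1)^{k/2}\lambda_f(W_N)\,\epsilon_p(f).
\end{equation}
For $Y\subset\Spec A$ we write $f\in Y$ if $\ker\lambda_f\in Y$.

The space $X=Q\otimes_\Lambda M$ has finite dimension over $Q$. Write it as a direct sum of $Q$-subspaces $X_i$ which are stable under $G_0$ and $A$, and indecomposable with this property. By Fitting's lemma, each element of $A$ is nilpotent or invertible on $X_i$. The nilpotent ones form a prime ideal $\fq_i$, which does not contain $p$.

\begin{definition}
The ideals $\fq_i$ are the \emph{large primes} of $A$.
\end{definition}

\begin{prop}\label{small}
Let $Y\subset\Spec A$ be constructible and contain no large prime. The number of newforms in $Y$ of weight $k$ and level $Np^n$ is $O(kp^{n/2})$. For each fixed $n$, it is bounded independently of $k$.
\end{prop}
\begin{proof}
We may assume $Y=V(I)\setminus V(s)$. If $X_i/IX_i\neq0$, then $I\subset\fq_i$, and so $s\in\fq_i$. Hence $M_Y=s^j(M/IM)$ is torsion for large $j$. Consider the sum of the $\lambda_f$-eigenspaces in $\Hom_{G_m}(M,V_k)$, for $f\in Y$. It is killed by $I$, and $s$ is invertible on it. So restriction embeds it in $\Hom_{G_m}(M_Y,V_k)$, and
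\[ \sum_{f\in Y\text{ of weight }k}\dim\pi_f^{G_m}\leq\dim\Hom_{G_m}(M_Y,V_k). \]
Take $m=\max(2,\lceil n/2\rceil)$, and let $f$ have level $Np^n$. The vector $t_p^mx_f$ is fixed by $G_m$ but not by $u(p^{m-1})$. So $\pi_f^{G_m}$ contains a character of $u(\ZZ_p)$ of order $p^m$. The group $T_0$ permutes these characters transitively, whence $\dim\pi_f^{G_m}\geq(p-1)p^{m-1}$. Both assertions now follow from Theorem \ref{torsion}.
\end{proof}

\begin{prop}\label{large}
Let $Y\subset\Spec A$ be constructible and contain a large prime $\fq$.
\begin{enumerate}
\item For all large even $k$, the set $Y$ contains $\gg k$ newforms of weight $k$ and level $N$.
\item The set $Y$ contains an even newform of weight two and level $Np^n$ with $n\geq2$.
\item The prime $\fq$ does not contain the image of $\fa$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume $Y=V(\fq)\setminus V(s)$ with $s\notin\fq=\fq_i$. Let $M_\fq$ be the image of $M$ in $X_i/\fq X_i$. It is not torsion, since $\fq$ acts nilpotently on $X_i$. On the other hand $M_\fq/sM_\fq$ is torsion. Let $\tau$ be a finite dimensional smooth representation of $G_0$, and put $W=\tau^*\otimes V_k$. The cuspidal part of $\Hom_{G_0}(M_\fq,W)$ is a semisimple $A$-module killed by $\fq$, and the kernel of $s$ on it lies in $\Hom_{G_0}(M_\fq/sM_\fq,W)$. By Lemma \ref{lower} and \eqref{dual}, there are $c>0$ and a torsion Iwasawa module $M'$, independent of $\tau$ and $k$, with
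\begin{multline}\label{count}
\sum_{f\in Y\text{ of weight }k}\dim\Hom_{G_0}(\tau,\pi_f)\\
\geq c\dim W-\dim\Hom_{G_0}(M',W)-\dim\Hom_{G_0}(\tau,\cE_k).
\end{multline}
For fixed $\tau$, the last two terms are bounded in $k$, by Theorem \ref{torsion}(1) and \eqref{cusps}. The case $\tau=1$ gives (1).

(2) Let $m$ be large, and let $\chi$ be a character of $\ZZ_p^\times$ such that $\chi^2$ has conductor $p^m$. Let $\tau_\chi$ be induced to $G_0$ from the character $g=\mat abcd\mapsto\chi(\det g)\chi(d)^{-2}$ of $I_m$. It is irreducible of dimension $(p+1)p^{m-1}$ \cite{Cas73b}, and trivial on $G_{m+1}$.

Suppose that an irreducible smooth $\pi$ contains $\tau_\chi$. Then a twist of $\pi$ has the same conductor $p^m$ as its central character. So $\pi$ is a principal series $\pi(\chi',\chi'^{-1})$ with $\chi'$ extending $\chi$. Its root number is $\chi(-1)$ and its conductor is at least $p^{2m}$. Since $\tau_\chi$ does occur in such a principal series, we also see that $\tau_\chi$ determines $\{\chi,\chi^{-1}\}$.

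Fix a sign $\delta$, and let $\tau$ be the sum of the $\tau_\chi$ with $\chi(-1)=\delta$. Then $\dim\tau\gg p^{2m}$, and $\dim\Hom(\tau,\sigma)\leq2p^{-m}\dim\sigma$ for every representation $\sigma$ of $G_0/G_{m+1}$. Take $k=2$ in \eqref{count}. By Theorem \ref{torsion}(2) and \eqref{cusps}, the last two terms are $O(p^m)$. So $Y$ contains a newform of weight two with $n\geq2$ and $\epsilon_p(f)=\delta$. As $W_N^2=1$, the element $W_N$ is congruent to a fixed sign modulo $\fq$. By \eqref{sign}, one choice of $\delta$ makes $f$ even.

(3) Let $\tau$ be a cuspidal representation of $\PGL_2(\FF_p)$; for $p=2$ this is the sign character of $S_3$. By \eqref{count}, some $f\in Y$ has $\tau\subset\pi_f$. Then the eigenspace $\cS[\lambda_f]$ contains $\tau\otimes V_k$. This representation has no coinvariants under $u(\ZZ_p)$, so it does not map to any principal series. As finite dimensional continuous representations of $G_0$ are semisimple, it does not map to any ordinary representation either. By Theorem \ref{PT}(2), $\lambda_f(\fa)\neq0$.
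\end{proof}

\section{The toric period of the winding element}\label{sec:toric}

Define $e\in M$ by $e(\Phi)=\Phi(\{0,\infty\},1)$. Since $t_p\in\Gamma_N$ fixes $\{0,\infty\}$, we have $t_pe=e$. Put
\[ \cN(M)=M^{t_p=1},\qquad \cF=\cN(M)_{T_0}, \]
and let $\bar e\in\cF$ be the class of $e$. With $w_N=\mat0{-1}N0$, define
\[ (\iota\Phi)(D,g)=-\Phi(w_ND,\,w_Ngw_N^{-1}). \]
Thus $\iota$ is the composite of $-W_N$ with the action of $w_N\in G$. It is an involution which commutes with $A$, inverts $T$ and fixes $e$. Hence
\[ \cF[1/p]=\cF^+\oplus\cF^-,\qquad\bar e\in\cF^+ . \]

We will use Mautner's observation. In a smooth or unitary representation of $G$, a vector fixed by $t_p$ is fixed by $G'$, because powers of $t_p^{\pm1}$ contract each $u(x)$ and each $\bar u(y)$ to the identity. Dually, let $M'$ be a closed $G$-stable subquotient of a power of $M$. Then $M'/(t_p-1)M'$ is a quotient of $M'_{G'}$, which is finitely generated over $\cO$.

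We also need the following results of Colmez.

\begin{theorem}\label{colmez}
\begin{enumerate}
\item If $\pi$ is an absolutely irreducible smooth representation of $G$ over $\FF$, then $(\pi^\vee)^{t_p=1}$ is finitely generated over $\FF[[T_0]]$.
\item If $\Pi$ is an absolutely irreducible, non-ordinary, admissible unitary Banach representation of $G$, then $(\Pi^*)^{t_p=1}$ embeds in a projective module of rank two over $\cO[[T_0]][1/p]$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $D$ be the \'etale $(\varphi,\Gamma)$-module attached to the representation by Colmez. There is a continuous $T$-equivariant map from the dual of the representation to $\varprojlim_\psi D$ (bounded sequences in case (2)), where $t_p$ acts by the shift. Its kernel is finite in case (1) and zero in case (2); see \cite[Ch.~II, IV]{Col10} and \cite[Ch.~III]{CD14}. The $t_p$-invariants of the target are $D^{\psi=1}$. This is the Iwasawa cohomology $H^1_{\mathrm{Iw}}(\QQ_p,V)$ of the corresponding Galois representation \cite{CC99}. It is finitely generated, its rank is $\dim V$, and its torsion is the space of invariants of $V$ over $\QQ_p(\mu_{p^\infty})$. In case (2), $V$ is absolutely irreducible of dimension two \cite{CDP14}, so there is no torsion. It remains to note that $\cO[[T_0]][1/p]$ is a finite product of principal ideal domains.
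\end{proof}

\begin{prop}\label{ranktwo}
The $A$-module $\cF$ is finitely generated. If $f$ is a newform with $\lambda_f(\fa)\neq0$, then $\cF\otimes_{A,\lambda_f}\Qb$ has dimension at most two.
\end{prop}
\begin{proof}
Let $I=(a_1,\dots,a_r)$ be an ideal of $A$, and let $M_I$ be the kernel of the surjection $M^r\to IM$. Apply the snake lemma to $t_p-1$. It shows that the kernel of
\begin{equation}\label{control}
\cN(M)/I\cN(M)\longrightarrow\cN(M/IM)
\end{equation}
embeds in $M_I/(t_p-1)M_I$. So this kernel is a subquotient of $(M_I)_{G'}$.

First take $I=\fm A$. The kernel is then finite. The target is finitely generated over $\FF[[T_0]]$, by Theorems \ref{PT}(1) and \ref{colmez}(1). Hence $\cF/\fm\cF$ is finite, and $\cF$ is finitely generated by the topological Nakayama lemma.

Now extend scalars so that $\lambda_f$ takes values in $\cO$, and take $I=\ker\lambda_f$. The group $G$ acts on $(M_I)_{G'}[1/p]$ through characters. So every eigencharacter of $Z$ on this space kills $\fa$, and \eqref{control} becomes injective after inverting $p$. The module $(M/IM)[1/p]$ is dual to $\cS[\lambda_f]$. By Theorem \ref{PT}(2), this is a sum of copies of one non-ordinary representation $\Pi$. There is only one copy, since the $\lambda_f$-eigenspace in $\cH_k$ is the irreducible representation $\pi_f$. By Theorem \ref{colmez}(2), the source of \eqref{control} is projective of rank at most two after inverting $p$. Its $T_0$-coinvariants thus have dimension at most two.
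\end{proof}

For a newform $f$ of weight $k$ and level $Np^n$, put $v_f=x_f\otimes\xi\in\cS\otimes\Qb$. This vector is fixed by $T_0$. Viewed as a linear form on $M$, it therefore induces
\[ \ell_f:\cF\otimes_{A,\lambda_f}\Qb\longrightarrow\Qb . \]

\begin{prop}\label{functional}
The form $\ell_f$ is nonzero and satisfies $\ell_f\circ\iota=\epsilon(f)\ell_f$. Moreover $\ell_f(\bar e)$ is a nonzero multiple of $L(f,k/2)$.
\end{prop}
\begin{proof}
The modular symbol of $f$ sends $\{r,s\}$ to $\int_r^sf(\tau)(\tau z+1)^{k-2}d\tau$, up to the choice of coordinates on $V_k$. The $T$-invariant component of its value on $\{0,\infty\}$ is a nonzero multiple of $\int_0^{i\infty}f(\tau)\tau^{k/2-1}d\tau$. Projection to the invariants of $\diag(-1,1)$ does not change this component. This proves the last assertion.

The matrix $w_Nt_p^n$ acts on $x_f$ by $\epsilon_p(f)$ and on $\xi$ by $(-1)^{k/2-1}$. So \eqref{sign} gives $\iota t_p^nv_f=\epsilon(f)v_f$, whence $\ell_f\circ\iota=\epsilon(f)\ell_f$.

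Suppose that $\ell_f=0$, and extend scalars so that $v_f\in\cS$. Then $v_f$ factors through $M/\cN(M)\simeq(t_p-1)M$. The quotient of $M$ by this submodule is finitely generated over $\cO$, so the resulting form extends to a continuous form $M\to L$. Hence
\[ v_f=(t_p-1)\Psi\qquad\text{for some }\Psi\in\cS . \]
For $t\in T_0$, the vector $(t-1)\Psi$ is fixed by $t_p$. It therefore lies in $\cS^{G'}$, a finite dimensional subspace of $\cE_2$. Some $a\in A[1/p]$ kills this subspace and has $\lambda_f(a)=1$. Replacing $\Psi$ by $a\Psi$, we may assume that $T_0$ fixes $\Psi$.

We claim that $\Psi$ is a finite vector for an open subgroup. We have
\[ \Psi=t_p^{-j}\Psi+\sum_{i=1}^jt_p^{-i}v_f,\qquad (u(1)-1)^{k-1}t_p^{-i}=t_p^{-i}(u(p^i)-1)^{k-1}. \]
The operator $(u(p^i)-1)^{k-1}$ kills $v_f$, and its value on $\Psi$ tends to zero as $i\to\infty$. Since $t_p$ is an isometry, we get $(u(1)-1)^{k-1}\Psi=0$. Using positive powers of $t_p$ in the same way gives $(\bar u(p^n)-1)^{k-1}\Psi=0$. By Mahler's expansion, $u(x)\Psi$ and $\bar u(y)\Psi$ are polynomials of degree at most $k-2$ in $x,y\in p^m\ZZ_p$, where $m=n+2$. Now
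\[ \mat1xy1\Psi=\bar u(y)\,u\Bigl(\frac x{1-xy}\Bigr)\Psi=u(x)\,\bar u\Bigl(\frac y{1-xy}\Bigr)\Psi , \]
because the three matrices have the same class in $G/T_0$. So $(1-xy)^{k-2}\mat1xy1\Psi$ is a polynomial of degree at most $k-2$ in each variable separately, and hence jointly. These matrices represent $G_mT_0/T_0$. Thus $G_m\Psi$ spans a finite dimensional space, as claimed.

The vectors which are finite for some open subgroup form a $G$-stable subspace. It is semisimple under the Lie algebra, and its $V_k$-isotypic part is $\cH_k\otimes V_k$. So it has a $T$-equivariant projection onto $\pi_f\otimes\xi$. Applying this projection to $v_f=(t_p-1)\Psi$ contradicts \eqref{newvector}.
\end{proof}

For each large prime $\fq$, choose a nonempty open subset $Y_\fq$ of the integral scheme $V(\fq)$ with the following properties. It avoids $V(p)$ and $V(\fa A)$. The modules $\cF^+$ and $\cF^-$ are free on it. The section $\bar e$ vanishes everywhere or nowhere on it. This is possible by Propositions \ref{large}(3) and \ref{ranktwo}.

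\begin{cor}\label{dichotomy}
Either every even newform in $Y_\fq$ has a nonzero central value, or none does.
\end{cor}
\begin{proof}
By Proposition \ref{large}(1), $Y_\fq$ contains newforms of level $N$ in two consecutive even weights. By \eqref{sign}, they have opposite root numbers. So $\cF^+$ and $\cF^-$ both have positive rank on $Y_\fq$, by Proposition \ref{functional}. By Proposition \ref{ranktwo}, both ranks are one. If $f\in Y_\fq$ is even, then $\ell_f$ is injective on the fibre of $\cF^+$. Hence $L(f,k/2)\neq0$ if and only if $\bar e$ is nonzero at $f$.
\end{proof}

\begin{lem}\label{base}
If $N=1$ and $p=2$, there is at most one large prime.
\end{lem}
\begin{proof}
Let $H\subset G_0$ be the image of the matrices $g\equiv1\pmod2$ with $\det g\equiv1\pmod4$. It is an open normal pro-$2$ subgroup containing $G_2$. Such a $g$ has trace congruent to $2$ modulo $4$, whereas involutions in $G$ have trace zero. So $H$ is torsion free, and $\cO[[H]]$ is a domain.

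We have $G_0=\PGL_2(\ZZ)H$, and $H$ contains the image of $\Gamma(2)$. As a $\Gamma(2)$-module, $\Delta_0$ is generated by $x=\{0,\infty\}$ and $y=\{1,\infty\}$. So $M$ is generated over $\cO[[H]]$ by the images of $x$ and $y$ under the $\Gamma_1$-equivariant map $D\mapsto(\Phi\mapsto\Phi(D,1))$. With $\alpha=u(-2)$ and $\beta=\bar u(-2)$, the identity $\{-1,\infty\}=\{-1,0\}+\{0,\infty\}$ reads
\[ (\alpha-\beta)y=(1-\beta)x . \]
This relation is nontrivial. Hence $X$ has dimension at most one over the skew field of fractions of $\cO[[H]]$, and there is at most one summand $X_i$.
\end{proof}

\begin{theorem}\label{even}
For all $N$ and $p\nmid N$, and for every large prime $\fq$, every even newform in $Y_\fq$ has a nonzero central value.
\end{theorem}
\begin{proof}
Call this assertion $\mathrm A(N,p)$. For $R\geq1$, let $\mathrm B(R)$ be the assertion that the number of even newforms of level $R$ and weight $k$ with vanishing central value is bounded in $k$. The second assertion involves no choice of prime.

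The complement of $\bigcup_\fq Y_\fq$ is constructible and contains no large prime. So, by Proposition \ref{small}, $\mathrm A(N,p)$ implies $\mathrm B(Np^n)$ for every $n\geq0$.

Conversely, $\mathrm B(N)$ implies $\mathrm A(N,p)$ for every $p\nmid N$. Indeed, by Proposition \ref{large}(1) and \eqref{sign}, $Y_\fq$ contains $\gg k$ even newforms of level $N$ for all large $k$ in one residue class modulo $4$. By $\mathrm B(N)$ one of them has a nonzero central value, and Corollary \ref{dichotomy} applies.

By induction on the number of prime factors of $N$, it remains to prove $\mathrm A(1,2)$. Luo \cite{Luo15} proves that a positive proportion of the eigenforms of level one and large weight $k\equiv0\pmod4$ have a nonzero central value. By Lemma \ref{base} and Proposition \ref{small}, there is exactly one large prime $\fq$, and all but boundedly many of these forms lie in $Y_\fq$. Corollary \ref{dichotomy} completes the proof.
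\end{proof}

\section{Heegner points and the proof of the main theorem}

Let $\Omega\subset X_0(N)^{\mathrm{rig}}$ be the locus of ordinary or cuspidal reduction. It is a connected affinoid with smooth irreducible reduction, so its residue classes are open discs. The canonical subgroup defines open immersions $s_n:\Omega\to X_0(Np^n)^{\mathrm{rig}}$ which preserve $q$-expansions at $\infty$. The quotient by the canonical subgroup defines a finite map $\varphi:\Omega\to\Omega$ of degree $p$ which lifts Frobenius. For $h\in S_2(\Gamma_0(Np^n))$, let $\log_h:J_0(Np^n)(\Qb)\to\Qb$ be the $p$-adic logarithm, paired with the differential $h\,dq/q$.

The next lemma is a form of results in \cite{LZZ18,KrL19}.

\begin{lem}\label{log}
Let $n\geq1$, and let $h=\sum a_jq^j\in S_2(\Gamma_0(Np^n))$ have coefficients in $\cO$, with $a_j=0$ whenever $p\mid j$. Then $\sum(a_j/j)q^j$ is the $q$-expansion of a rigid function $F_h$ on $\Omega$ with $|F_h|\leq1$, and
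\[ \log_h(s_n(x)-\infty)=F_h(x)\qquad(x\in\Omega). \]
\end{lem}
\begin{proof}
The operator $\theta=q\,d/dq$ acts on $p$-adic modular forms and raises the weight by two \cite[Ch.~V]{Kat76}. The series is the limit of $\theta^{(p-1)p^m-1}h$, so it is a $p$-adic modular form of weight zero. This gives $F_h$, and the bound is the $q$-expansion principle.

Let $c(x)$ be the difference of the two sides. Both sides are primitives of $h\,dq/q$. An abelian integral is analytic on every open disc in the curve, whatever the reduction type \cite[\S3]{KRZ16}. So $c$ is constant on residue classes. The correspondence $U_p$ sends $s_n(x)$ to the sum of the $s_n(y)$ with $\varphi(y)=x$, and sends $\infty$ to $p\cdot\infty$. Since $U_ph=0$, the left side sums to zero over each fibre of $\varphi$. So does $F_h$, by its $q$-expansion. Each fibre lies in a single residue class, and therefore $pc=0$.
\end{proof}

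Let $K$ be an imaginary quadratic field in which all primes dividing $2Np$ split, and let $\chi_K$ be its character. Let $\mathfrak p$ be the prime of $K$ determined by $K\subset\Qb$, and fix an ideal $\mathfrak N$ with $\cO_K/\mathfrak N\simeq\ZZ/N$. Consider the Heegner point
\[ P_{K,n}=\sum_E\bigl((E,E[\mathfrak N\mathfrak p^n])-\infty\bigr)\in J_0(Np^n)(K), \]
where $E$ runs over the elliptic curves with complex multiplication by $\cO_K$. These curves are ordinary, and $E[\mathfrak p^n]$ is the canonical subgroup. For $h$ as in Lemma \ref{log}, we get
\begin{equation}\label{heegner}
\log_h(P_{K,n})=\sum_EF_h(E,E[\mathfrak N])\in\cO .
\end{equation}
The right side does not depend on $n$. We denote it by $\log_h(P_K)$, and extend this notation linearly in $h$. A newform of weight two and level $Np^n$ with $n\geq2$ has $a_p=0$, so the notation applies to it.

\begin{prop}\label{element}
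There is an element $\cL_K\in A$ such that $\lambda_f(\cL_K)=\log_f(P_K)$ for all newforms $f$ of weight two and level $Np^n$ with $n\geq2$.
\end{prop}
\begin{proof}
For each $j$ prime to $p$ there is $T_j\in A$ with $\lambda_f(T_j)=a_j(f)$ for all such $f$. Indeed, for a prime $\ell\mid N$ we can take $T_\ell=0$ if $\ell^2\mid N$, and $T_\ell=-W_\ell$ otherwise. The other $T_j$ are given by the Hecke relations.

Take a finite set of these newforms, stable under $\mathrm{Gal}(\Qb/L)$. Let $S$ be the lattice of forms in their span with coefficients in $\cO$. It is saturated in $\cO[[q]]$, so the coefficients $a_j$ with $p\nmid j$ generate its $\cO$-dual. By \eqref{heegner}, there is a finite sum with $\log_h(P_K)=\sum c_ja_j(h)$ on $S$ and $c_j\in\cO$. The element $\sum c_jT_j$ has the required values on our finite set. The conditions on $\cL_K$ are closed and $A$ is compact, so they can all be met at once.
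\end{proof}

\begin{lem}\label{GZ}
For $f$ as in Proposition \ref{element}, we have $\lambda_f(\cL_K)\neq0$ if and only if $L(f,s)L(f\otimes\chi_K,s)$ has a simple zero at $s=1$.
\end{lem}
\begin{proof}
Let $J_f$ be the $\QQ$-simple quotient of $J_0(Np^n)$ attached to $f$, and let $P\in J_f(K)$ be the image of $P_{K,n}$. By Gross--Zagier \cite{GZ86}, the product has a simple zero if and only if $P$ has infinite order. If $P$ is torsion, then $\log_f(P)=0$.

Suppose that $P$ has infinite order and $\log_f(P)=0$. The logarithm of $P$ is then a nonzero vector in a hyperplane of $\mathrm{Lie}\,J_f$ defined over $\overline\QQ$. By the $p$-adic analytic subgroup theorem \cite{FP15}, $P$ lies in an algebraic subgroup whose Lie algebra is contained in this hyperplane. So the identity component $B$ of the Zariski closure of $\ZZ P$ is a nonzero proper abelian subvariety defined over $K$. Complex conjugation acts on $P$, modulo torsion, as the Fricke involution does, that is, by a sign. Hence $B$ is defined over $\QQ$, which is a contradiction.
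\end{proof}

This use of the analytic subgroup theorem also appears in work of Burungale--Skinner--Wan.

\begin{proof}[Proof of Theorem \ref{main}]
Part (2) follows from Theorem \ref{even} and from Proposition \ref{small}, applied to the complement of $\bigcup_\fq Y_\fq$.

For part (1), let $\fq$ be a large prime. By Proposition \ref{large}(2), $Y_\fq$ contains an even newform $f_0$ of weight two whose level is divisible by $p^2$. By Theorem \ref{even}, $L(f_0,1)\neq0$. By Bump--Friedberg--Hoffstein \cite{BFH90}, there is an imaginary quadratic field $K(\fq)$, split at all primes dividing $2Np$, such that $L(f_0\otimes\chi_{K(\fq)},s)$ has a simple zero at $s=1$. Lemma \ref{GZ} gives $\lambda_{f_0}(\cL_{K(\fq)})\neq0$. Therefore $\cL_{K(\fq)}\notin\fq$.

Let $Y$ be the common zero locus of the elements $\cL_{K(\fq)}$, as $\fq$ runs over the large primes. It contains no large prime. By Lemma \ref{GZ}, every newform of weight two and level $Np^n$, with $n\geq2$ and $\ord_{s=1}L(f,s)\geq2$, lies in $Y$. By Proposition \ref{small}, there are $O(p^{n/2})$ of them.
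\end{proof}

\begin{proof}[Proof of Corollary \ref{rank}]
We now let $f$ run over all weight two newforms of level $R_f$ dividing $Np^n$. Let $d_f$ be the number of divisors of $Np^n/R_f$. Let $r_f=\ord_{s=1}L(f,s)$, and let $\rho_f$ be the dimension of $J_f(\QQ)\otimes\QQ$ over the coefficient field of $f$. The dimension, the analytic rank and the rank of $J_0(Np^n)$ are then
\[ \sum d_f,\qquad\sum d_fr_f,\qquad\sum d_f\rho_f . \]
Apply Theorem \ref{main} to each divisor of $N$. It gives
\[ \sum_{r_f\geq2}d_f\ll\sum_{j\leq n}(n-j+1)p^{j/2}\ll p^{n/2}. \]
The condition $r_f\leq1$ is invariant under Galois conjugation \cite{GZ86}. When it holds, we have $\rho_f=r_f=(1-\epsilon(f))/2$, and the Tate--Shafarevich group of $J_f$ is finite \cite{GZ86,KL89,Nek07}. This proves the last assertion of the corollary.

For the remaining forms we have $r_f\ll\log R_f\ll n$ \cite[Prop 5.7]{IK04}. We also have $\rho_f\ll1$. Indeed, let $\Sigma$ consist of $\infty$ and the primes dividing $Np$, and let $V_f$ be the $p$-adic Tate module attached to $f$. Kummer theory gives
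\[ \rho_f\leq\dim H^1(G_{\QQ,\Sigma},V_f)\leq\dim H^1(G_{\QQ,\Sigma},\overline V_f^{\,\mathrm{ss}}). \]
Only finitely many residual representations occur, since the algebra $A$ for each divisor of $N$ has finitely many maximal ideals, all with finite residue field.

It remains to show that $\sum d_f\epsilon(f)\ll p^{n/2}$. Let $t(R)$ be the trace of the Fricke involution on $S_2(\Gamma_0(R))$. The oldforms attached to $f$ contribute $-\epsilon(f)$ to $t(R)$ if $R/R_f$ is a square, and zero otherwise. By M\"obius inversion,
\[ \sum_{R_f=R}\epsilon(f)=-\sum_{d^2\mid R}\mu(d)\,t(R/d^2). \]
By the Riemann--Hurwitz formula, $t(R)=1-\nu(R)/2$, where $\nu(R)$ is the number of fixed points of the involution. For $R>4$, this number is $h(-4R)+h(-R)$ if $R\equiv3\pmod4$, and $h(-4R)$ otherwise \cite{Ogg74}. For $R=N'p^j$ with $N'\mid N$, the class number formula for quadratic orders gives $\nu(R)\ll p^{j/2}$. Summing over $j$ with the weights $d_f$ gives the required bound.
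\end{proof}

\begin{thebibliography}{DDSMS99}
\bibitem[AB07]{AB07} K. Ardakov, K. A. Brown, \emph{Primeness, semiprimeness and localisation in Iwasawa algebras}, Trans. Amer. Math. Soc. 359 (2007).
\bibitem[AW14]{AW14} K. Ardakov, S. Wadsley, \emph{Verma modules for Iwasawa algebras are faithful}, M\"unster J. Math. 7 (2014).
\bibitem[AS86]{AS86} A. Ash, G. Stevens, \emph{Modular forms in characteristic $\ell$ and special values of their $L$-functions}, Duke Math. J. 53 (1986).
\bibitem[BF18]{BF18} O. Balkanova, D. Frolenkov, \emph{Non-vanishing of automorphic $L$-functions of prime power level}, Monatsh. Math. 185 (2018).
\bibitem[BDP13]{BDP13} M. Bertolini, H. Darmon, K. Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. 162 (2013).
\bibitem[Bru95]{Bru95} A. Brumer, \emph{The rank of $J_0(N)$}, Ast\'erisque 228 (1995).
\bibitem[BFH90]{BFH90} D. Bump, S. Friedberg, J. Hoffstein, \emph{Nonvanishing theorems for $L$-functions of modular forms and their derivatives}, Invent. Math. 102 (1990).
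\bibitem[BKNO25]{BKNO25} A. Burungale, S. Kobayashi, K. Nakamura, K. Ota, \emph{A local sign decomposition for symplectic self-dual Galois representations of rank two}, arXiv:2508.17776.
\bibitem[CE09]{CE09} F. Calegari, M. Emerton, \emph{Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms}, Ann. of Math. 170 (2009).
\bibitem[Cas73a]{Cas73a} W. Casselman, \emph{On some results of Atkin and Lehner}, Math. Ann. 201 (1973).
\bibitem[Cas73b]{Cas73b} W. Casselman, \emph{The restriction of a representation of $\GL_2(k)$ to $\GL_2(\mathfrak o)$}, Math. Ann. 206 (1973).
\bibitem[CC99]{CC99} F. Cherbonnier, P. Colmez, \emph{Th\'eorie d'Iwasawa des repr\'esentations $p$-adiques d'un corps local}, J. Amer. Math. Soc. 12 (1999).
\bibitem[Col10]{Col10} P. Colmez, \emph{Repr\'esentations de $\GL_2(\QQ_p)$ et $(\varphi,\Gamma)$-modules}, Ast\'erisque 330 (2010).
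\bibitem[CD14]{CD14} P. Colmez, G. Dospinescu, \emph{Compl\'et\'es universels de repr\'esentations de $\GL_2(\QQ_p)$}, Algebra Number Theory 8 (2014).
\bibitem[CDP14]{CDP14} P. Colmez, G. Dospinescu, V. Pa\v{s}k\={u}nas, \emph{The $p$-adic local Langlands correspondence for $\GL_2(\QQ_p)$}, Camb. J. Math. 2 (2014).
\bibitem[CW21]{CW21} P. Colmez, S. Wang, \emph{Une factorisation de la cohomologie compl\'et\'ee et du syst\`eme de Beilinson--Kato}, preprint (2021).
\bibitem[DDSMS99]{DDSMS99} J. Dixon, M. du Sautoy, A. Mann, D. Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge, 1999.
\bibitem[Eme10]{Eme10} M. Emerton, \emph{Ordinary parts of admissible representations of $p$-adic reductive groups I}, Ast\'erisque 331 (2010).
\bibitem[Fu24]{Fu24} W. Fu, \emph{Sharp bounds on multiplicities of Bianchi modular forms}, Ann. of Math. 200 (2024).
\bibitem[Fu25]{Fu25} W. Fu, \emph{Simple Iwasawa modules with large canonical dimension of quaternion algebra over $\QQ_p$}, arXiv preprint (2025).
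\bibitem[FP15]{FP15} C. Fuchs, D. H. Pham, \emph{The $p$-adic analytic subgroup theorem revisited}, $p$-Adic Numbers Ultrametric Anal. Appl. 7 (2015).
\bibitem[GZ86]{GZ86} B. Gross, D. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. 84 (1986).
\bibitem[Har79]{Har79} M. Harris, \emph{$p$-adic representations arising from descent on abelian varieties}, Compositio Math. 39 (1979); correction, 121 (2000).
\bibitem[IK04]{IK04} H. Iwaniec, E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem[ILS00]{ILS00} H. Iwaniec, W. Luo, P. Sarnak, \emph{Low lying zeros of families of $L$-functions}, Publ. Math. IH\'ES 91 (2000).
\bibitem[IS00]{IS00} H. Iwaniec, P. Sarnak, \emph{The non-vanishing of central values of automorphic $L$-functions and Landau--Siegel zeros}, Israel J. Math. 120 (2000).
\bibitem[Kap50]{Kap50} I. Kaplansky, \emph{The Weierstrass theorem in fields with valuations}, Proc. Amer. Math. Soc. 1 (1950).
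\bibitem[KRZ16]{KRZ16} E. Katz, J. Rabinoff, D. Zureick-Brown, \emph{Uniform bounds for the number of rational points on curves of small Mordell--Weil rank}, Duke Math. J. 165 (2016).
\bibitem[Kat76]{Kat76} N. Katz, \emph{$p$-adic interpolation of real analytic Eisenstein series}, Ann. of Math. 104 (1976).
\bibitem[KL89]{KL89} V. Kolyvagin, D. Logachev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Algebra i Analiz 1 (1989).
\bibitem[KMV00]{KMV00} E. Kowalski, P. Michel, J. VanderKam, \emph{Non-vanishing of high derivatives of automorphic $L$-functions at the center of the critical strip}, J. Reine Angew. Math. 526 (2000).
\bibitem[KrL19]{KrL19} D. Kriz, C. Li, \emph{Goldfeld's conjecture and congruences between Heegner points}, Forum Math. Sigma 7 (2019).
\bibitem[LZZ18]{LZZ18} Y. Liu, S. Zhang, W. Zhang, \emph{A $p$-adic Waldspurger formula}, Duke Math. J. 167 (2018).
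\bibitem[Loe20]{Loe20} D. Loeffler, \emph{$P$-adic $L$-functions in universal deformation families}, arXiv:2003.13738.
\bibitem[Luo15]{Luo15} W. Luo, \emph{Nonvanishing of the central $L$-values with large weight}, Adv. Math. 285 (2015).
\bibitem[Mur95]{Mur95} M. R. Murty, \emph{The analytic rank of $J_0(N)(\QQ)$}, CMS Conf. Proc. 15 (1995).
\bibitem[Nak23]{Nak23} K. Nakamura, \emph{Zeta morphisms for rank two universal deformations}, Invent. Math. 234 (2023).
\bibitem[Nek07]{Nek07} J. Nekov\'a\v{r}, \emph{The Euler system method for CM points on Shimura curves}, London Math. Soc. Lecture Note Ser. 320 (2007).
\bibitem[Ogg74]{Ogg74} A. Ogg, \emph{Hyperelliptic modular curves}, Bull. Soc. Math. France 102 (1974).
\bibitem[PT21]{PT21} V. Pa\v{s}k\={u}nas, S.-N. Tung, \emph{Finiteness properties of the category of mod $p$ representations of $\GL_2(\QQ_p)$}, Forum Math. Sigma 9 (2021).
\bibitem[Roh84]{Roh84} D. Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. 75 (1984).
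\bibitem[ST02]{ST02} P. Schneider, J. Teitelbaum, \emph{Banach space representations and Iwasawa theory}, Israel J. Math. 127 (2002).
\end{thebibliography}

\end{document}
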